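\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[The sharp range of the chain rule for the Jacobian]{The sharp range of the coarea formula and the chain rule for the Jacobian determinant, and the H\"older mapping problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
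We show that the strong coarea formula and the strong chain rule for the distributional Jacobian hold in $W^{s,p}$, $0<s<1$, $1\le p\le\infty$, if and only if $s\ge\frac n{n+1}$ and $sp\ge n$. This range contains the critical H\"older space $C^{0,n/(n+1)}$. It follows that $C^{1,2/3}$ isometric immersions of positively curved spheres are rigid, and that no disk has a $\frac23$-H\"older embedding into the Heisenberg group $\HH$. We also construct locally $\alpha$-H\"older homeomorphisms $\R^3\to\HH$ for every $\alpha<\frac23$. This determines the admissible exponents in Gromov's H\"older equivalence problem for $\HH$.
\end{abstract}

\maketitle

\section{Setting and statement of main results}

Throughout, $n\ge2$ and $\Omega\subset\R^n$ is a bounded open set with smooth boundary. For $s\in(0,1)$ and $p\in[1,\infty)$, the space $W^{s,p}(\Omega)$ consists of those $u\in L^p(\Omega)$ for which
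\[
[u]_{W^{s,p}}^p=\int_\Omega\int_\Omega\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\dd x\dd y
\]
is finite. We put $W^{s,\infty}=C^{0,s}$ and $\X=W^{\frac{n-1}n,n}(\Omega;\R^n)$. Brezis and Nguyen \cite{BN} proved that $u\mapsto\det\nabla u$ extends from $C^1(\overline\Omega;\R^n)$ to a continuous map $u\mapsto Ju$ from $\X$ to the dual of $C^1_c(\Omega)$. Gladbach and Olbermann \cite{GO} established coarea formulae and chain rules for $Ju$ in certain subspaces of $\X$, and asked how far these extend. We answer this question for all $s$ and $p$.

The formulae involve the maps $u^a=\frac{u-a}{|u-a|}$, $a\in\R^n$. For $u\in\X$, these may fail to lie in $\X$ for a set of $a$ of positive measure \cite{Det}. We therefore fix a smooth $\varphi:[0,\infty)\to[0,1]$ with $\varphi=0$ near $0$ and $\varphi=1$ on $[1,\infty)$, and set $u^{a,\rho}=\varphi(|u-a|/\rho)\,u^a\in\X$. Let $\omega_n$ be the volume of the unit ball.

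\begin{theorem}[Weak coarea formula and chain rule]\label{thm:weak}
Let $u\in\X$. The limit $Ju^a:=\lim_{\rho\to0}Ju^{a,\rho}$ exists in the sense of distributions for almost every $a\in\R^n$. It agrees with the Jacobian of $u^a$ for almost every $a$ such that $u^a\in\X$. For every Lipschitz $F\in C^1(\R^n;\R^n)$, in particular for $F=\mathrm{id}$, and every $\psi\in C^1_c(\Omega)$,
\[
\langle J(F\circ u),\psi\rangle=\frac1{\omega_n}\int_{\R^n}\det\nabla F(a)\,\langle Ju^a,\psi\rangle\dd a .
\]
\end{theorem}

With slices of a current in place of $Ju^a$, this formula is due to Tu and Wu \cite{TW}. The only addition here is the identification with the Jacobians of the maps $u^a$, which was left open for $\X$ in \cite[Remark 1]{GO}.

Our main results concern the strong formulae. We write $|T|_{TV}$ for the total variation of a distribution $T$ on $\Omega$, and $u^*(x)$ for the Lebesgue value of $u$ at a Lebesgue point $x$.

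\begin{theorem}[Strong coarea formula and chain rule]\label{thm:strong}
Let $s\in[\frac n{n+1},1)$ and $p\le\infty$ with $sp\ge n$. Let $u\in W^{s,p}(\Omega;\R^n)$ with $|Ju|_{TV}<\infty$. Then $|Ju|$-almost every point is a Lebesgue point of $u$, and the following hold.
\begin{itemize}
\item[(i)] For almost every $a$, $Ju^a$ is a finite measure, and
\[
|Ju|_{TV}=\frac1{\omega_n}\int_{\R^n}|Ju^a|_{TV}\dd a .
\]
\item[(ii)] For every Lipschitz $F\in C^1(\R^n;\R^n)$,
\[
J(F\circ u)=\det\nabla F(u^*)\,Ju\quad\text{as measures on }\Omega .
\]
\end{itemize}
\end{theorem}

\begin{theorem}[Sharpness]\label{thm:counter}
Let $s\in(0,1)$ and $p\in[1,\infty]$ with $s<\frac n{n+1}$ or $sp<n$. Then there are $u\in C^0(\overline\Omega;\R^n)\cap W^{s,p}\cap\X$ and a smooth Lipschitz map $F$ such that $Ju=0$ and $J(F\circ u)\ne0$. Both \emph{(i)} and \emph{(ii)} fail for this $u$.
\end{theorem}

The study of such formulae goes back to \cite{JS,DL}. In \cite[Theorem 2]{GO} they are proved for $u\in C^0\cap W^{\frac n{n+1},n+1}$ and smooth $F$. Theorem \ref{thm:strong} removes the continuity assumption and includes $s=\frac n{n+1}$, $n+1<p\le\infty$. The delicate case is $C^{0,n/(n+1)}$. There the usual estimates give an error term that is bounded but not small, and we need a Liouville theorem to show that it vanishes. Theorem \ref{thm:counter} answers the question in \cite[Section 5.2]{GO} in the negative. For $n=2$ and $s<\frac23$ it can be deduced from the work of Wenger and Young \cite{WY}, whose subdivision scheme we follow.

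In \cite{GO} the strong chain rule is related to two problems in geometry. For the first, we reach the endpoint of Borisov's range $\alpha>\frac23$.

\begin{theorem}\label{thm:weyl}
Let $g$ be a smooth metric of positive curvature on $S^2$. Every isometric immersion $f\in C^{1,2/3}(S^2;\R^3)$ is an embedding onto the boundary of a convex body. It is unique up to isometries of $\R^3$.
\end{theorem}

We do not decide whether this remains true for any exponent below $\frac23$. The second problem we solve completely. Let $\HH$ be the first Heisenberg group with its Carnot--Carath\'eodory distance.

\begin{theorem}\label{thm:heis}
For $\alpha\in(0,1]$ the following are equivalent:
\begin{itemize}
\item[(a)] $\alpha<\frac23$;
\item[(b)] there is a locally $\alpha$-H\"older homeomorphism from $\R^3$ onto $\HH$;
\item[(c)] there is an $\alpha$-H\"older embedding of the closed two-dimensional disk into $\HH$.
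\end{itemize}
\end{theorem}

Gromov's conjecture predicted the threshold $\frac12$. Earlier work on both problems is discussed in Section \ref{sec:geo}.

\subsection*{Plan of the paper}
Section \ref{sec:id} contains the identity on which the analysis rests. Theorem \ref{thm:weak} is proved in Section \ref{sec:weak}. Theorem \ref{thm:strong} is proved in Section \ref{sec:strong} for $p<\infty$ and in Section \ref{sec:hoelder} for $p=\infty$. Section \ref{sec:counter} gives the counterexamples, and Section \ref{sec:geo} the proofs of Theorems \ref{thm:weyl} and \ref{thm:heis}. The construction of the homeomorphisms, in Section \ref{sec:homeo}, can be read independently.

\subsection*{Some notation}
We write $A\lesssim B$ for $A\le CB$, and $B_r=B(0,r)$. Components of maps carry upper indices. The Brouwer degree is $\deg(u,V,a)$, and $|E|$ is the Lebesgue measure of a set $E$. Functions on $\Omega$ are tacitly extended to compactly supported functions on $\R^n$ of the same regularity. We fix a standard mollifier $\eta$ supported in $B_1$, and put $\eta_t=t^{-n}\eta(\cdot/t)$ and $w_t=\eta_t*w$.

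\section{An identity for the distributional Jacobian}\label{sec:id}

We use the extension method of \cite{BN,GO}. Let
\[
\Lambda_tw(x)=\frac1t\fint_{B(x,t)}|w(y)-w(x)|\dd y .
\]
The kernels $\nabla\eta_t$ and $\partial_t\eta_t$ have mean zero, so $|\nabla w_t|+|\partial_tw_t|\lesssim\Lambda_tw$. For $u\in\X$ set $P_t=(\cof\nabla u_t)^T\partial_tu_t$. By Cramer's rule, the components of $P_t$ are, up to sign, $n\times n$ minors of $(\nabla u_t,\partial_tu_t)$. Hence
\begin{equation}\label{eq:P}
|\det\nabla u_t|+|P_t|\lesssim\prod_{i=1}^n\Lambda_tu^i .
\end{equation}
By Jensen's inequality and Fubini's theorem,
\begin{equation}\label{eq:PL1}
\int_0^1\|P_t\|_{L^1}\dd t\lesssim\int_0^1t^{-2n}\int_{B_t}\|u(\cdot+z)-u\|_{L^n}^n\dd z\dd t\lesssim\|u\|_\X^n .
\end{equation}

\begin{lemma}\label{lem:id}
Let $u\in\X$, let $h:\R^n\to\R$ be bounded and continuous, and let $\psi\in C^1_c(\Omega)$. Then
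$\langle J_hu,\psi\rangle:=\lim_{t\to0}\int\psi\,h(u_t)\det\nabla u_t\dd x$ exists, and for every $\e\in(0,1]$,
\begin{equation}\label{eq:id}
\langle J_hu,\psi\rangle=\int\psi\,h(u_\e)\det\nabla u_\e\dd x+\int_0^\e\!\!\int h(u_t)\,P_t\cdot\nabla\psi\dd x\dd t .
\end{equation}
If $F\in C^1(\R^n;\R^n)$ is Lipschitz, then $J(F\circ u)=J_{\det\nabla F}\,u$. In particular $Ju=J_1u$.
\end{lemma}

\begin{proof}
Piola's identity gives $\partial_t\det\nabla u_t=\Div P_t$. Moreover $\nabla u_t\,P_t=(\det\nabla u_t)\,\partial_tu_t$. So for smooth $h$,
\[
\partial_t\big(h(u_t)\det\nabla u_t\big)=\Div\big(h(u_t)P_t\big).
\]
Test with $\psi$ and integrate over $t\in(\tau,\e)$. The resulting identity extends to continuous $h$ by approximation, and \eqref{eq:PL1} allows us to let $\tau\to0$. Composition with a Lipschitz map is continuous on $\X$, by Vitali's convergence theorem applied to the difference quotients. Thus $F\circ u_t\to F\circ u$ in $\X$, which gives the last claim.
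\end{proof}

If $u$ is bounded, no growth conditions on $h$ and $F$ are needed. We record three consequences.

\begin{itemize}
\item[(J1)] Each $h\in C_c^\infty(\R^n)$ equals $\det\nabla F_h$ for the smooth Lipschitz map $F_h(y)=\big(\int_0^{y_1}h(t,y_2,\dots,y_n)\dd t,\,y_2,\dots,y_n\big)$. So $J_hu=J(F_h\circ u)$.
\item[(J2)] Suppose that $v_j\to v$ uniformly and that $v_j$ is bounded in $C^{0,\beta}$ for some $\beta>\frac{n-1}n$. Then $v_j\to v$ in $\X$, and so $J_hv_j\to J_hv$ for every smooth $h$.
\item[(J3)] Let $u\in\X$ be continuous, $V\Subset\Omega$ open and $h\in C_c^\infty(\R^n\setminus u(\partial V))$. If $\psi\in C^1_c(V)$ equals $1$ near $V\cap u^{-1}(\supp h)$, then
\[
\langle J_hu,\psi\rangle=\int_{\R^n}h(a)\deg(u,V,a)\dd a .
\]
This is the classical change of variables formula for $u_t$, with $t$ small.
\end{itemize}

\section{Proof of the weak chain rule}\label{sec:weak}

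\begin{proof}[Proof of Theorem \ref{thm:weak}]
Take $\e=1$ in \eqref{eq:id}. Push the measure $|\det\nabla u_1|\dd x$ forward by $u_1$, and the measure $|P_t|\dd x\dd t$ by $(x,t)\mapsto u_t(x)$. Both images are finite. They are absolutely continuous, because each of the two maps is a submersion where the corresponding density is non-zero. Let $\ell\in L^1(\R^n)$ be the sum of their densities. Then for each $\psi$ there is a function $\tau_\psi$ with $|\tau_\psi|\le\|\psi\|_{C^1}\ell$ such that $\langle J_hu,\psi\rangle=\int h\,\tau_\psi$ for all bounded continuous $h$.

Let $\Pi(y)=\varphi(|y|)y/|y|$ and $k=\det\nabla\Pi$. Then $k\in C_c^\infty(\R^n)$ and $\int k=\omega_n$. Since $u^{a,\rho}=\Pi((u-a)/\rho)$, Lemma \ref{lem:id} gives
\[
\langle Ju^{a,\rho},\psi\rangle=\int_{\R^n}\rho^{-n}k\Big(\frac{b-a}\rho\Big)\tau_\psi(b)\dd b .
\]
This tends to $\omega_n\tau_\psi(a)$ at Lebesgue points of $\tau_\psi$. At Lebesgue points of $\ell$ it is bounded by $C(a)\|\psi\|_{C^1}$, uniformly in $\rho$. Using a countable $C^1$-dense set of test functions, we see that $Ju^a$ exists for almost every $a$, and that
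\begin{equation}\label{eq:weak}
\langle J_hu,\psi\rangle=\frac1{\omega_n}\int_{\R^n}h(a)\langle Ju^a,\psi\rangle\dd a
\end{equation}
for all bounded continuous $h$. The choice $h=\det\nabla F$ gives the chain rule.

It remains to compare the two meanings of $Ju^a$. Put $\varphi^{a,\rho}=\varphi(|u-a|/\rho)$. We have
\[
\int_{\R^n}\big|\varphi(|b-a|/\rho)-\varphi(|b'-a|/\rho)\big|^n\dd a\lesssim\min(|b-b'|,\rho)^n .
\]
By dominated convergence, $\int[\varphi^{a,\rho}]^n_{W^{(n-1)/n,n}}\dd a\to0$. So along some sequence $\rho\to0$ these seminorms tend to zero for almost every $a$. For all but countably many $a$, we also have $\varphi^{a,\rho}\to1$ almost everywhere. If in addition $u^a\in\X$, then
\[
|(u^a-u^{a,\rho})(x)-(u^a-u^{a,\rho})(y)|\le|\varphi^{a,\rho}(x)-\varphi^{a,\rho}(y)|+(1-\varphi^{a,\rho}(x))\,|u^a(x)-u^a(y)|
\]
and dominated convergence show that $u^{a,\rho}\to u^a$ in $\X$ along this sequence.
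\end{proof}

\section{Proof of the strong chain rule}\label{sec:strong}

In this section and the next, $\alpha=\frac n{n+1}$. Let $\Y=W^{\alpha,n+1}$. We use the estimate
\begin{equation}\label{eq:dual}
|\langle Ju,\psi\rangle|\lesssim\|u\|_\Y^n\|\psi\|_\Y\qquad(u\in\Y,\ \psi\in C^1_c(\Omega))
\end{equation}
from \cite[Proposition 1]{GO}. The next lemma is a standard capacity argument.

\begin{lemma}\label{lem:leb}
If $u\in\Y$ and $|Ju|_{TV}<\infty$, then $|Ju|$-almost every point is a Lebesgue point of $u$.
\end{lemma}

\begin{proof}
Choose $v_j\in C_c^\infty(\R^n;\R^n)$ with $\|u-v_j\|_\Y\le4^{-j}$. Let $w=\sum_j2^j|u-v_j|\in\Y$, and let $W=Mw$ be its centered maximal function. It is lower semicontinuous. It belongs to $\Y$, because $|W(\cdot+z)-W|\le M(w(\cdot+z)-w)$. If $W(x)<\infty$, then $\limsup_{r\to0}\fint_{B(x,r)}|u-v_j(x)|\le2^{-j}W(x)$ for every $j$, so $x$ is a Lebesgue point.

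Let $K\subset\{W=\infty\}$ be compact and $O$ open with $K\subset O\subset\Omega$. Take $\zeta\in C_c^\infty(O;[0,1])$ with $\zeta=1$ near $K$. The functions $\zeta\min(W/j,1)$ equal $1$ near $K$ and tend to zero in $\Y$. Mollifying them gives $\psi_j\in C_c^\infty(O;[0,1])$ with the same two properties. Now $|Ju(K)|\le|\langle Ju,\psi_j\rangle|+|Ju|(O\setminus K)$. Let $j\to\infty$, using \eqref{eq:dual}, and then shrink $O$ to $K$. We get $Ju(K)=0$ for all such $K$, and the claim follows by inner regularity.
\end{proof}

Now let $u$ be as in Theorem \ref{thm:strong}. If $sp>n$, then $u$ is continuous. If $sp=n$, then $u\in\Y$ by the Sobolev embedding. In either case $|Ju|$-almost every point is a Lebesgue point, and at such points $u_\e\to u^*$.

We next isolate the error in the chain rule, in the way that the energy flux is isolated for the Euler equations \cite{CET,DR}. Set
\[
R_\e=\int_0^\e P_t\dd t,\qquad\theta_\e=-\nabla u_\e\,R_\e .
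\]
Let $h\in C_c^\infty(\R^n)$. Apply \eqref{eq:id} to $Ju=J_1u$ with the test function $\psi h(u_\e)$:
\[
\int\psi h(u_\e)\det\nabla u_\e\dd x=\langle Ju,\psi h(u_\e)\rangle-\int h(u_\e)R_\e\cdot\nabla\psi\dd x+\int\psi\,\nabla h(u_\e)\cdot\theta_\e\dd x .
\]
Since $R_\e\to0$ in $L^1$ by \eqref{eq:PL1}, we obtain
\begin{equation}\label{eq:defect}
\langle J_hu,\psi\rangle=\int\psi\,h(u^*)\dd Ju+\lim_{\e\to0}\int\psi\,\nabla h(u_\e)\cdot\theta_\e\dd x .
\end{equation}

\begin{proposition}\label{prop:main}
Under the assumptions of Theorem \ref{thm:strong}, $J_hu=h(u^*)Ju$ for all $h\in C_c^\infty(\R^n)$.
\end{proposition}

\begin{proof}[Proof for $p<\infty$]
We have $u\in W^{\alpha,q}$ with $q=\max(p,n+1)$; for $p<n+1$ this is the Sobolev embedding. Therefore
\[
\|\Lambda_tu\|_{L^q}^q\lesssim t^{(\alpha-1)q}\int_{B_t}\frac{\|u(\cdot+z)-u\|_{L^q}^q}{|z|^{n+\alpha q}}\dd z=o(t^{(\alpha-1)q}),
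\]
and so $\|\Lambda_tu\|_{L^{n+1}(\Omega)}=o(t^{-1/(n+1)})$. By \eqref{eq:P} and H\"older's inequality,
\[
\|\theta_\e\|_{L^1(\Omega)}\lesssim\|\Lambda_\e u\|_{L^{n+1}(\Omega)}\int_0^\e\|\Lambda_tu\|^n_{L^{n+1}(\Omega)}\dd t\to0 .
\]
Hence the last term in \eqref{eq:defect} vanishes.
\end{proof}

The case $p=\infty$ is proved in the next section. As in \cite{DL}, the coarea formula then follows from the chain rule.

\begin{proof}[Proof of Theorem \ref{thm:strong}]
By Proposition \ref{prop:main} and \eqref{eq:weak}, for every $\psi\in C_c^1(\Omega)$ we have
\begin{equation}\label{eq:push}
(u^*)_\#(\psi\,Ju)=\omega_n^{-1}\langle Ju^a,\psi\rangle\dd a
\end{equation}
as finite measures on $\R^n$. Integrating $\det\nabla F$ against both sides and using Theorem \ref{thm:weak} gives (ii).

If $A\subset\R^n$ is a Borel null set, \eqref{eq:push} shows that $\chi_A(u^*)Ju=0$. Hence $(u^*)_\#|Ju|=m(a)\dd a$ for some $m\in L^1(\R^n)$. Write $Ju=\sigma|Ju|$ with $\sigma=\pm1$, and disintegrate $|Ju|=\int\mu_a\,m(a)\dd a$ into probability measures $\mu_a$ on the fibers of $u^*$. Applying \eqref{eq:push} to a countable dense set of $\psi$ gives $Ju^a=\omega_nm(a)\,\sigma\mu_a$ for almost every $a$. Thus $|Ju^a|_{TV}=\omega_nm(a)$, which proves (i).
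\end{proof}

\section{The chain rule at the critical H\"older exponent}\label{sec:hoelder}

For $u\in C^{0,\alpha}$ the fields $\theta_\e$ are merely bounded. We shall blow up at a point where their weak limit is approximately constant, and apply the following Liouville theorem. Its proof is an iteration on superlevel sets in the style of De Giorgi, at a point where one component is touched from above.

\begin{proposition}\label{prop:liouville}
Let $\alpha=\frac n{n+1}$, $v\in C^{0,\alpha}(B_1;\R^n)$ and $\xi\in\R^n$. If $J_hv=\xi\cdot\nabla h(v)$ in $B_1$ for all $h\in C^\infty(\R^n)$, then $\xi=0$.
\end{proposition}

\begin{proof}
Suppose $\xi\ne0$. Replacing $v$ by $Ov+b$, with $O\in SO(n)$ and $b\in\R^n$, replaces $\xi$ by $O\xi$. So we may assume $\xi=ce_1$ with $c>0$.

Let $g=v^n$. For large $L$, the function $g(x)-L|x|^2$ attains its maximum over $\overline B_{1/2}$ at an interior point $x_0$. Then $g(x)\le g(x_0)+L|x-x_0|$ on $B_{1/2}$. After translations in the domain and the target we have, for some $r_0\in(0,1)$,
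\[
v(0)=0,\qquad g(x)\le L|x|\quad\text{in }B_{3r_0}.
\]
For $\delta\in(0,r_0)$ set
\[
A=\{g>-\delta\},\qquad m(r)=|A\cap B_r|,\qquad w=\big(\tfrac12(v^1)^2,\,v^2,\dots,v^{n-1},\,(g+\delta)_+\big).
\]
For $n=2$, only the first and last components are present. All constants below are independent of $\delta$.

Choose smooth $H_j$ with $H_j\to(\cdot+\delta)_+$ uniformly, $0\le H_j'\le1$, and $H_j'\to\chi_{(-\delta,\infty)}$ pointwise. The hypothesis with $h(y)=y_1H_j'(y_n)$ says that
\[
J\big(\tfrac12(v^1)^2,v^2,\dots,v^{n-1},H_j(g)\big)=c\,H_j'(g).
\]
By (J2) we may pass to the limit and obtain
\begin{equation}\label{eq:Jw}
Jw=c\,\chi_A .
\end{equation}

Let $\delta\le r\le r_0$ and $0<t\le r$. On $B_{3r}$ we have $|v^1|\lesssim r^\alpha$ and $0\le w^n\lesssim r$, and $w^n$ vanishes outside $A$. Consequently, on $B_{2r}$,
\[
\Lambda_tw^1\lesssim r^\alpha t^{\alpha-1},\qquad\Lambda_tw^i\lesssim t^{\alpha-1}\quad(1<i<n).
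\]
For $x,y\in B_{3r}$ we also have $|w^n(x)-w^n(y)|\lesssim\min(|x-y|^\alpha,r)(\chi_A(x)+\chi_A(y))$. This gives
\[
\int_{B_{2r}}\Lambda_tw^n\dd x\lesssim t^{-1}\min(t^\alpha,r)\,m(3r)\le t^{\alpha(1-\frac1{2n})-1}\,r^{\frac1{2n}}\,m(3r).
\]
Put $\beta=(n-1)(\alpha-1)+\alpha(1-\frac1{2n})=\frac1{2(n+1)}$. Multiplying the estimates, we find
\[
\int_{B_{2r}}\prod_{i=1}^n\Lambda_tw^i\dd x\lesssim r^{\alpha+\frac1{2n}}\,t^{\beta-1}\,m(3r).
\]
Take $\psi\in C_c^1(B_{2r};[0,1])$ with $\psi=1$ on $B_r$ and $|\nabla\psi|\le2/r$. We combine \eqref{eq:Jw}, \eqref{eq:P}, and \eqref{eq:id} for $w$ with $h=1$ and $\e=r$:
\[
c\,m(r)\le\langle Jw,\psi\rangle\lesssim r^{\alpha+\frac1{2n}}\Big(r^{\beta-1}+\frac1r\int_0^rt^{\beta-1}\dd t\Big)m(3r)\lesssim r^\gamma\,m(3r),
\]
where $\gamma=\alpha-1+\frac1{2n}+\beta=\frac1{2n(n+1)}>0$.

Hence there is $r_1\in(0,r_0]$, independent of $\delta$, such that $m(r)\le3^{-(n+2)}m(3r)$ for $\delta\le r\le r_1$. For $\delta=3^{-j}r_1$, iteration gives $m(\delta)\lesssim\delta^{n+2}$. On the other hand, $g(0)=0$ and $g\in C^{0,\alpha}$, so $A$ contains the ball $B_{c'\delta^{1/\alpha}}$ for some $c'>0$. For small $\delta$ this ball lies in $B_\delta$, so $m(\delta)\gtrsim\delta^{n/\alpha}=\delta^{n+1}$. Letting $j\to\infty$ gives a contradiction.
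\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} for $p=\infty$]
Now $u\in C^{0,\alpha}$, so $\Lambda_tu\lesssim t^{-1/(n+1)}$ and $\theta_\e$ is bounded in $L^\infty$. Let $\theta$ be its weak-$*$ limit along some sequence $\e\to0$. Since $u_\e\to u$ uniformly, \eqref{eq:defect} becomes
\begin{equation}\label{eq:theta}
J_hu=h(u)Ju+\nabla h(u)\cdot\theta\qquad\text{for all }h\in C^\infty(\R^n).
\end{equation}
Almost every $x_0\in\Omega$ is a Lebesgue point of $\theta$ and satisfies $|Ju|(B(x_0,r))=O(r^n)$. Fix such a point and let $v^{(r)}(x)=r^{-\alpha}(u(x_0+rx)-u(x_0))$. These maps are bounded in $C^{0,\alpha}(B_1)$, so they converge uniformly to some $v\in C^{0,\alpha}(B_1;\R^n)$ along a sequence $r\to0$.

Let $\psi\in C^1_c(B_1)$. Apply \eqref{eq:theta} with the function $h(r^{-\alpha}(\cdot-u(x_0)))$ and the test function $r^{-n\alpha}\psi((\cdot-x_0)/r)$. After a change of variables this reads
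\[
\langle J_hv^{(r)},\psi\rangle=O(r^{n-n\alpha})+r^{n-(n+1)\alpha}\int\psi(x)\,\nabla h(v^{(r)}(x))\cdot\theta(x_0+rx)\dd x .
\]
Since $(n+1)\alpha=n$, (J2) gives $J_hv=\theta(x_0)\cdot\nabla h(v)$. By Proposition \ref{prop:liouville}, $\theta(x_0)=0$. So $\theta=0$ almost everywhere.
\end{proof}

\section{Counterexamples to the strong chain rule}\label{sec:counter}

Let $Q=[0,1]^n$, and let $\Sigma\subset\R^n$ be the set of points with at least one integer coordinate. A continuous map $\gamma:\partial Q\to\Sigma$ has a winding number $w_\gamma$, namely the degree of any extension to $Q$. It is constant on each open lattice cube. We call $\gamma$ \emph{balanced} if $\int w_\gamma=0$.

\begin{lemma}\label{lem:subdiv}
There are a constant $C_0$ and a finite set $\F$ of balanced Lipschitz maps $\partial Q\to\Sigma$, containing a map $\gamma_*$ with $w_{\gamma_*}\ne0$, with the following property. Let $\gamma\in\F$, let $k\ge2$ and $N\ge C_0k^{n+1}$ be integers, and let $Q_i=x_i+rQ$, $1\le i\le N$, be disjoint cubes in the interior of $Q$. Then there is a Lipschitz map
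\[
\Phi:Q\setminus\textstyle\bigcup_i\operatorname{int}Q_i\to\Sigma
\]
such that, for $x\in\partial Q$, $\Phi(x)=k\gamma(x)$ and $\Phi(x_i+rx)=b_i+\gamma_i(x)$, with $b_i\in\Z^n$ and $\gamma_i\in\F$.
\end{lemma}

\begin{proof}
It suffices to find a continuous $\Phi$. Indeed, we can then approximate it by a Lipschitz map with the same boundary values, and project back to $\Sigma$ radially from the centers of the lattice cubes. The perforated cube arises from its boundary, together with arcs joining $\partial Q$ to the holes, by attaching one $n$-cell. So we must write the class of $k\gamma$ in $\pi_{n-1}(\Sigma)$ as a sum (for $n=2$, a product of conjugates) of at most $C_0k^{n+1}$ lattice translates of members of $\F$. We include the zero map in $\F$, for use on the remaining holes.

Let $n\ge3$. Then $\Sigma$ is $(n-2)$-connected. By the Hurewicz theorem, $\gamma\mapsto w_\gamma$ identifies $\pi_{n-1}(\Sigma)$ with the group of finitely supported integer functions on the lattice cubes. Take $\F=\{0,\gamma_*\}$ with $w_{\gamma_*}=\chi_{Q+e_1}-\chi_Q$. Then $w_{k\gamma_*}=\chi_{kQ+ke_1}-\chi_{kQ}$ is a telescoping sum of $k^{n+1}$ lattice translates of $w_{\gamma_*}$.

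Let $n=2$. Edge paths in $\Sigma$ starting at $0$ are words in two letters $a,b$. Such a path is closed and balanced exactly if the word is trivial in the integer Heisenberg group $\langle a,b\mid[a,[a,b]],[b,[a,b]]\rangle$. A nilpotent group of class two satisfies a cubic isoperimetric inequality \cite{GHR}: a trivial word of length $\ell$ is a product of at most $C\ell^3$ conjugates of the relators and their inverses. Let $\F$ consist of these four loops and $0$, and let $\gamma_*=[a,[a,b]]$. For $\gamma\in\F$ the loop $k\gamma$ is balanced and has length at most $10k$, so the inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $N=\lceil C_0k^{n+1}\rceil$. There is $c=c(n)\in(0,1)$ such that cubes $Q_i$ as in the lemma exist whenever $r\le cN^{-1/n}$. We choose $k$ and such an $r$ with
\begin{equation}\label{eq:param}
(Nr^n)^{1/p}<kr^s,\qquad Nr<k^n .
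\end{equation}
If $sp<n$, take $k=2$ and $r$ small. If $s<\frac n{n+1}$, take $r=cN^{-1/n}$ and $k$ large; then $Nr^n<1$, $kr^s\gtrsim k^{1-s(n+1)/n}$ and $Nrk^{-n}\lesssim k^{-1/n}$. From now on constants may depend on $k$ and $r$.

For each $\gamma\in\F$ fix $\Phi$, $b_i$, $\gamma_i$ as in the lemma, and a Lipschitz extension $u_0^\gamma:Q\to\R^n$ of $\gamma$. Define recursively
\[
u^\gamma_{j+1}=k^{-1}\Phi\ \text{ outside }\textstyle\bigcup_iQ_i,\qquad u^\gamma_{j+1}(x_i+rx)=k^{-1}\big(b_i+u_j^{\gamma_i}(x)\big)\ \text{ for }x\in Q .
\]
These maps are Lipschitz and equal $\gamma$ on $\partial Q$. Write $u_j=u_j^{\gamma_*}$. By induction there are $N^j$ disjoint cubes of side $r^j$ with the following properties.
\begin{itemize}
\item The difference $v_j=u_{j+1}-u_j$ vanishes outside these cubes, $|v_j|\lesssim k^{-j}$, and $|\nabla v_j|\lesssim(kr)^{-j}$.
\item Outside these cubes $u_j$ takes values in a null set, so $\det\nabla u_j=0$ almost everywhere there.
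\item On each cube $\int|\det\nabla u_j|\lesssim k^{-jn}$ and, since the members of $\F$ are balanced, $\int\det\nabla u_j=0$.
\end{itemize}
After a similarity we may assume $Q\subset\Omega$. Extend $u_j$ to $\R^n$ by even reflections. Interpolation between $L^q$ and $W^{1,q}$ gives
\[
\|v_j\|_{W^{\sigma,q}(\Omega)}\lesssim\big((Nr^n)^{1/q}k^{-1}r^{-\sigma}\big)^j\qquad(0<\sigma<1,\ 1\le q\le\infty).
\]
By \eqref{eq:param}, $u_j$ converges to a map $u$ uniformly, in $W^{s,p}$ and in $\X$. Subtracting a constant from $\psi$ on each cube, we find
\[
|\langle Ju_j,\psi\rangle|\lesssim(Nk^{-n}r)^j\|\nabla\psi\|_{L^\infty}\to0 .
\]
So $Ju=0$. But $u=\gamma_*$ on $\partial Q$. Let $h\in C_c^\infty$ have integral one and support in an open lattice cube where $w_{\gamma_*}\ne0$. By (J1) and (J3), $J(F_h\circ u)\ne0$, so (ii) fails. By Theorem \ref{thm:weak}, $Ju^a\ne0$ for $a$ in a set of positive measure, so (i) fails too.
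\end{proof}

\section{Two geometric problems linked to the strong chain rule}\label{sec:geo}

\subsection{The $C^{1,\alpha}$ Weyl problem}

Rigidity for $\alpha>\frac23$ is due to Borisov; a short proof and the original references are in \cite{CDS}. Newell and Nguyen \cite{NN} treat embeddings of class $C^1\cap W^{1+\frac23,3}$, which does not contain $C^{1,2/3}$. Local flexibility is known for $\alpha<\frac13$ \cite{CHI}. Below, the use of the degree follows \cite{CDS,GO}, and the argument with height functions is that of Chern and Lashof \cite{CL}.

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
Let $N\in C^{0,2/3}(S^2;S^2)$ be the Gauss map of $f$. Let $K_g$ be the curvature of $g$, and $\sigma$ the area form of the unit sphere. Work first in an oriented chart so small that $N$ takes its values in a compact part of the domain of an area and orientation preserving chart $\Phi$. Put $\nu=\Phi\circ N$.

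The commutator estimate $\|(vw)_t-v_tw_t\|_{C^1}\lesssim t^{2\alpha-1}\|v\|_{C^{0,\alpha}}\|w\|_{C^{0,\alpha}}$ (see \cite{CDS}) shows that the metrics $g^t$ induced by $f_t$ converge to $g$ in $C^1_{\mathrm{loc}}$. If $N^t$ is the normal of $f_t$, then by Gauss' theorem $\det\nabla(\Phi\circ N^t)=K_{g^t}\sqrt{\det g^t}$. The right hand side is the curl of a connection form, which is a smooth function of $g^t$ and $\nabla g^t$. With (J2) we get $J\nu=K_g\sqrt{\det g}$. Theorem \ref{thm:strong} now yields $J_h\nu=h(\nu)K_g\sqrt{\det g}$ for smooth $h$.

Take smooth maps $N_j:S^2\to S^2$ that are bounded in $C^{0,2/3}$ and converge uniformly to $N$. By (J2) and a partition of unity, $h(N_j)N_j^*\sigma\to h(N)K_g\dd A_g$ in distributions, for every $h\in C^\infty(S^2)$. As in (J3), it follows that
\begin{equation}\label{eq:gauss}
\int_Vh(N)K_g\dd A_g=\int_{S^2}h\,\deg(N,V,\cdot)\,\sigma
\end{equation}
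whenever $V\subset S^2$ is open and $h$ vanishes near $N(\partial V)$. For $V=S^2$, the Gauss--Bonnet theorem gives $\deg N=1$, and hence $N_\#(K_g\dd A_g)=\sigma$. Since $K_g>0$, \eqref{eq:gauss} also gives $\deg(N,V,b)\ge1$ for every $b\in N(V)\setminus N(\partial V)$.

Fix a countable base of smooth disks $V$. Each $N(\partial V)$ has Hausdorff dimension at most $\frac32$, so almost every $b$ avoids all these sets. Such a $b$ has only one preimage. Otherwise we could find $V$ with $1=\deg(N,V,b)+\deg(N,S^2\setminus\overline V,b)\ge2$.

Thus for almost every $x\in S^2$, both $N(x)$ and $-N(x)$ have a single preimage. The height function $f\cdot N(x)$ then has just two critical points, its maximum and its minimum, and $x$ is one of them. So $f(x)$ lies on the boundary of the convex hull $\mathcal C$ of $f(S^2)$. By continuity this holds for all $x$. Since $N$ is onto, $\mathcal C$ has interior points. By invariance of domain, the locally injective map $f:S^2\to\partial\mathcal C$ is a covering, and hence a homeomorphism. Uniqueness follows from Pogorelov's theorem that an intrinsic isometry between closed convex surfaces is the restriction of an isometry of $\R^3$ \cite[Chapter III]{Pog}.
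\end{proof}

\subsection{The H\"older mapping problem}

We realize $\HH$ as $\R^3$ with the product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$. The forms $\mathrm dx$, $\mathrm dy$ and $\Theta=\mathrm dz-x\dd y$ are left invariant. Declaring them orthonormal defines a Riemannian distance $d_R$, which is locally bi-Lipschitz equivalent to the Euclidean one. Allowing only curves tangent to $\ker\Theta$ defines the Carnot--Carath\'eodory distance $d_{CC}\ge d_R$. Both distances are left invariant and proper, and they induce the Euclidean topology. The dilation $\delta_\lambda(x,y,z)=(\lambda x,\lambda y,\lambda^2z)$ multiplies $d_{CC}$ by $\lambda$. In particular, $d_{CC}(0,(x,y,z))$ is comparable to $|x|+|y|+|z|^{1/2}$.

Smooth maps into $\HH$ are locally $\frac12$-H\"older. Gromov \cite{Gro} excluded embedded surfaces for $\alpha>\frac23$, and the conjecture named after him is that there are none for $\alpha>\frac12$. For $\alpha>\frac23$, Z\"ust \cite{Zus} showed that maps of the disk factor through a tree. For $\alpha<\frac23$, Wenger and Young \cite{WY} constructed fillings of Lipschitz loops and proper maps $\R^3\to\HH$ of degree one, but these maps are not injective. The filling problem for $\alpha=\frac23$ is listed as open in \cite{HMS}. Recently Schikorra \cite{Sch} disproved the analogous conjecture in the Heisenberg groups of dimension at least seven. An appendix to that paper discusses an approach, described there as unverified, to embedded disks in $\HH$ with some exponent above $\frac12$.

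The implication (b)$\Rightarrow$(c) in Theorem \ref{thm:heis} is obvious. The implication (c)$\Rightarrow$(a) is contained in the next proposition, which also settles the filling problem at $\frac23$.

\begin{proposition}\label{prop:nofill}
Let $B\subset\R^2$ be the unit disk. No $\frac23$-H\"older map $f:\overline B\to\HH$ is injective on $\partial B$.
\end{proposition}

\begin{proof}
The components $f^i$ lie in $C^{0,2/3}$, and
\[
|f^3(q)-f^3(p)-f^1(p)(f^2(q)-f^2(p))|\lesssim|p-q|^{4/3}.
\]
Integrating against $\nabla\eta_t(p-q)$ and using $|f^1-f^1_t|\,|\nabla f^2_t|\lesssim t^{1/3}$, we see that $\omega_t=\mathrm df^3_t-f^1_t\dd f^2_t$ is $O(t^{1/3})$, locally uniformly in $B$. Since $\mathrm d\omega_t=-\mathrm df^1_t\wedge\mathrm df^2_t$, we get $J(f^1,f^2)=0$. For $i=1,2$ we have
\[
\mathrm df^i_t\wedge\mathrm df^3_t=\mathrm d(f^i_t\omega_t)+\mathrm d(f^i_tf^1_t)\wedge\mathrm df^2_t .
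\]
So $J(f^i,f^3)=J(f^if^1,f^2)$, and this vanishes by Theorem \ref{thm:strong} applied to $(f^1,f^2)$.

By bilinearity, $J(\ell_1(f),\ell_2(f))=0$ for all linear forms $\ell_1,\ell_2$ on $\R^3$. By Theorem \ref{thm:strong} again, $J(\ell_1(f)^j,\ell_2(f)^k)=0$ for all $j,k\ge0$. Powers of linear forms span the polynomials, and polynomials are dense in $C^1$ on balls. With (J2) we conclude that $J(F\circ f)=0$ for every smooth $F:\R^3\to\R^2$.

Suppose $f$ is injective on $\partial B$. By Tietze's theorem and approximation, there is a smooth $F$ with $|F\circ f-\mathrm{id}|<\frac14$ on $\partial B$. Then $\deg(F\circ f,B_r,0)=1$ for $r$ close to $1$. By (J3), $J_h(F\circ f)\ne0$ for some $h\in C_c^\infty(\R^2)$. As $J(F\circ f)=0$, this contradicts Theorem \ref{thm:strong}.
\end{proof}

\subsection{Construction of the homeomorphisms}\label{sec:homeo}

It remains to prove (a)$\Rightarrow$(b). As in \cite{WY}, we compose rescaled copies of a single map. The new ingredient is that this map can be a diffeomorphism whose inverse is so well controlled that the resulting dynamics is expanding. The limit is then injective, by the argument Shub \cite{Shu} used to conjugate expanding maps. The diffeomorphism sends vertical lines to almost horizontal curves. In this subsection, norms of differentials refer to the left invariant Riemannian metric.

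\begin{proposition}\label{prop:phi}
For every $\vartheta\in(0,1)$ there is a constant $C$ such that for every $\e\in(0,\frac12)$ there is a smooth diffeomorphism $\phi$ of $\HH$ satisfying, at every point $p$,
\[
d_{CC}(\phi(p),p)\le C,\qquad\|D\phi\|\le C,\qquad\|(D\phi)^{-1}\|\le C\e^{-2-\vartheta},\qquad|\phi^*\Theta(\partial_z)|\le C\e .
\]
\end{proposition}

\begin{proof}
We take $\phi=\Psi\circ S$. The map $S$ turns vertical lines into curves that run almost in the direction $\partial_x$, except inside the walls
\[
W=\{\dist(x,2\Z)<\tfrac15\}.
\]
The map $\Psi$ makes $\partial_x$ almost horizontal everywhere, and $\partial_z$ almost horizontal in $W$.

Each map is defined on a slab of width $2$ in $x$, and extended so as to commute with the left translation $T(x,y,z)=(x+2,y,z+2y)$. This translation preserves both distances, as well as $\Theta$, $\partial_x$, $\partial_z$ and $W$. On the slab, the Riemannian and Euclidean norms are uniformly comparable, and a bounded Euclidean displacement is a bounded $d_{CC}$-displacement. So it suffices to prove Euclidean estimates there. All constants are independent of $\e$.

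\smallskip
\emph{Step 1: the map $S$.} We work on $0\le x\le2$ and fix the following smooth functions.
\begin{itemize}
\item Increasing diffeomorphisms $\sigma_0\le\sigma_1$ of $[0,2]$, equal to the identity outside $I=[\frac1{10},\frac{19}{10}]$, with $\sigma_0(\frac32)<\frac15$ and $\sigma_1(\frac12)>\frac95$.
\item A $1$-periodic function $\beta$ that equals $0$ on $[0,\frac14]$, increases on $[\frac14,\frac12]$, equals $1$ on $[\frac12,\frac34]$ and decreases on $[\frac34,1]$.
\item Non-decreasing functions $A_0,A_1$ with $A_i(z+1)=A_i(z)+1$, such that $A_0$ rises from $0$ to $1$ on $[0,\frac14]$ and $A_1$ rises from $0$ to $1$ on $[\frac12,\frac34]$.
\item Non-negative $\chi_0\in C_c^\infty((0,\frac32))$ and $\chi_1\in C_c^\infty((\frac12,2))$ with $\chi_0+\chi_1\le1$, such that $\chi_0+\chi_1=1$ and $\chi_0'\le0$ on $I$.
\end{itemize}
Put
\begin{align*}
\sigma(x,z)&=(1-\beta(z))\sigma_0(x)+\beta(z)\sigma_1(x),\\
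\zeta(x,z)&=\chi_0(x)A_0(z)+\chi_1(x)A_1(z)+(1-\chi_0(x)-\chi_1(x))\,z,\\
S(x,y,z)&=\big(\sigma,\ y,\ (1-\e)\zeta+\e z\big).
\end{align*}
Near $x=0$ and $x=2$ this is the identity, so the extension is smooth. The displacement and the differential of $S$ are bounded.

We have $\partial_x\sigma\ge c>0$ and $\partial_z\zeta\ge0$. Outside $I$, $\partial_z\sigma=0$. On $I$,
\[
\partial_z\sigma\,\partial_x\zeta=(\sigma_1-\sigma_0)\,\chi_0'\,\beta'\,(A_0-A_1)\le0,
\]
because $A_0-A_1=1$ where $\beta'>0$, and $A_0-A_1=0$ where $\beta'<0$. Hence $\det DS\ge c\e$, and $\|(DS)^{-1}\|\lesssim\e^{-1}$.

The derivative $\partial_z\zeta$ can be non-zero only in three cases. If $x\notin I$, then $\sigma=x$. If $x<\frac32$ and $z\in[0,\frac14]+\Z$, then $\sigma<\frac15$. If $x>\frac12$ and $z\in[\frac12,\frac34]+\Z$, then $\sigma>\frac95$. In each case the image point lies in $W$. Therefore
\begin{equation}\label{eq:S}
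DS(p)\,\partial_z=s_1\partial_x+s_2\partial_z,\qquad|s_1|+|s_2|\lesssim1,\qquad s_2=\e\ \text{ unless }S(p)\in W .
\end{equation}

\smallskip
\emph{Step 2: the map $\Psi$.} We work on $|x|\le1$. Fix an odd integer $N$ with $\frac2{N+1}\le\vartheta$. Let $\xi_0\not\equiv0$ be smooth and $1$-periodic, with mean zero and $|\xi_0|\le1$, and vanishing on some interval. Let $b$ be smooth and $1$-periodic, with mean one and $b\,\xi_0\equiv0$. With $c_0^{-1}=\int_0^1\xi_0^{N+1}$, set
\[
\xi=\xi_0^N,\qquad\gamma(z)=c_0\int_0^z\xi_0,\qquad\kappa(z)=c_0\int_0^z\xi_0^{N+1},\qquad e(z)=\kappa(z)-z .
\]
Then $\xi$, $\gamma$ and $e$ are $1$-periodic, and
\begin{equation}\label{eq:kappa}
\kappa'=\xi\gamma'\ge0,\qquad b\,\xi=0,\qquad|\xi'|\lesssim|\xi_0|^{N-1}\lesssim(\kappa')^{1-\vartheta}.
\end{equation}
Let $\rho,m,l$ be smooth even functions of $x$, non-decreasing in $|x|$, which rise from $0$ to $1$ as $|x|$ runs through $[\frac15,\frac25]$, $[\frac25,\frac35]$ and $[\frac35,\frac45]$ respectively. We take for $l$ the $N$-th power of such a function, so that $|l'|\lesssim l^{1-\vartheta}$. With $\varsigma=\sgn x$ and $\tau=z+\rho(x)$, define
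\begin{align*}
X&=(1-m)\,\xi(\tau)+\varsigma m,\\
Y&=(1-l)\Big(\gamma(\tau)+\big(\varsigma e(z)-\gamma(z)\big)\int_z^\tau b\Big),\\
Z&=\tau+(1-l)\,e(\tau).
\end{align*}
These functions of $(x,z)$ are smooth, since $\varsigma$ only multiplies terms that vanish for $|x|\le\frac15$. We claim that
\begin{equation}\label{eq:leg}
\partial_xZ=X\,\partial_xY\ \text{ for }|x|\le1,\qquad\partial_zZ=X\,\partial_zY\ \text{ for }|x|\le\tfrac15 .
\end{equation}
There are four zones to check.
\begin{itemize}
\item For $|x|\le\frac15$, $(X,Y,Z)=(\xi,\gamma,\kappa)(z)$. Both identities follow from $\kappa'=\xi\gamma'$.
\item For $\frac15\le|x|\le\frac25$, we have $X=\xi(\tau)$, $\partial_xZ=\rho'\kappa'(\tau)$ and $\partial_xY=\rho'\big(\gamma'(\tau)+(\varsigma e-\gamma)(z)\,b(\tau)\big)$. Now use \eqref{eq:kappa}.
\item For $\frac25\le|x|\le\frac35$, we have $\tau=z+1$, $Y=\varsigma e(z)$ and $Z=\kappa(z)+1$. Neither $Y$ nor $Z$ depends on $x$.
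\item For $|x|\ge\frac35$, we have $X=\varsigma$, $Y=\varsigma(1-l)e(z)$ and $Z=z+1+(1-l)e(z)$. Both sides equal $-l'e(z)$.
\end{itemize}
Now set
\[
\Psi(x,y,z)=\big((1-\e)X+\e x,\ \ y+Y,\ \ (1-\e)Z+\e\tau\big).
\]
For $|x|\ge\frac45$ this equals $(\varsigma+\e(x-\varsigma),y,z+1)$. The extension is therefore given by $(1+\e(x-1),y,z+1)$ on both sides of $x=1$, and it is smooth. The displacement and the differential of $\Psi$ are bounded. On the slab, $\Psi$ differs from $(X,y+Y,Z)$ by $O(\e)$ in $C^1$. So \eqref{eq:leg} gives
\begin{equation}\label{eq:Psi}
|\Psi^*\Theta(\partial_x)|\lesssim\e\ \text{ on }\HH,\qquad|\Psi^*\Theta(\partial_z)|\lesssim\e\ \text{ on }W .
\end{equation}

To estimate the inverse, use $(x,\tau)$ in place of $(x,z)$. This change of variables and its inverse have bounded differentials. The differential of $(\Psi^1,\Psi^3)$ with respect to $(x,\tau)$ has the entries
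\begin{align*}
a_{11}&=\e+(1-\e)\,m'(\varsigma-\xi), & a_{12}&=(1-\e)(1-m)\,\xi',\\
a_{21}&=-(1-\e)\,l'e, & a_{22}&=\e+(1-\e)\big(l+(1-l)\kappa'\big).
\end{align*}
Here $a_{22}\ge\e$. Also $a_{11}\ge\e$, because $m'\varsigma=|m'|$ and $|\xi|\le1$. For $|x|\le\frac35$ we have $l=0$, $a_{21}=0$ and $|a_{12}|\lesssim(\kappa')^{1-\vartheta}$. For $|x|\ge\frac35$ we have $a_{12}=0$ and $|a_{21}|\lesssim l^{1-\vartheta}$. So the matrix is always triangular, and its off-diagonal entry is $O(a_{22}^{1-\vartheta})$. The entries of its inverse are therefore $O(\e^{-1-\vartheta})$. Since $\Psi^2=y+Y(x,z)$ with $\nabla Y$ bounded, we obtain $\|(D\Psi)^{-1}\|\lesssim\e^{-1-\vartheta}$.

\smallskip
\emph{Step 3: conclusion.} The map $\phi=\Psi\circ S$ satisfies the first three estimates by Steps 1 and 2, and the fourth by \eqref{eq:S} and \eqref{eq:Psi}. It is a local diffeomorphism. It is proper, because its displacement is bounded. Hence it is a covering of $\R^3$, and so a diffeomorphism.
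\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heis}, (a)$\Rightarrow$(b)]
Given $\alpha<\frac23$, choose $\vartheta\in(0,1)$ with $\alpha':=\frac{2+2\vartheta}{3+5\vartheta}\ge\alpha$. For small $\e$, take $\phi$ from Proposition \ref{prop:phi} and put
\[
\lambda=\e^{-2-2\vartheta},\qquad L=\e^{-3-5\vartheta},\qquad G=\delta_\lambda\circ\phi .
\]
Then $\lambda=L^{\alpha'}$. In the left invariant frame, $D\delta_\lambda=\operatorname{diag}(\lambda,\lambda,\lambda^2)$. So $\|(DG)^{-1}\|\le C\e^\vartheta\le\frac12$ for small $\e$. As $G$ is a diffeomorphism, this implies
\begin{equation}\label{eq:expand}
d_R(G(p),G(q))\ge2\,d_R(p,q).
\end{equation}

For a tangent vector $v$, let $|v|_h=|\mathrm dx(v)|+|\mathrm dy(v)|$ and $\|v\|_\e=|v|_h+\e|\Theta(v)|$. Write $v$ as a horizontal vector plus $\Theta(v)\partial_z$. Proposition \ref{prop:phi} then gives
\[
|D\phi\,v|_h\lesssim|v|_h+|\Theta(v)|\le\e^{-1}\|v\|_\e,\qquad|\Theta(D\phi\,v)|\lesssim\|v\|_\e .
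\]
Hence $\|DG\,v\|_\e\lesssim(\lambda\e^{-1}+\e\lambda^2)\|v\|_\e\le2\e^{-3-4\vartheta}\|v\|_\e$. For small $\e$ we thus have $\|DG\,v\|_\e\le L\|v\|_\e$. Fix such an $\e$; constants may now depend on it. Iterating, we get
\begin{equation}\label{eq:lip}
d_R(G^j(p),G^j(q))\lesssim L^j\,d_R(p,q)\qquad\text{for all }j\ge0 .
\end{equation}

Let $H_j=\delta_\lambda^{-j}\circ G^j$. Then $H_{j+1}=\delta_\lambda^{-j}\circ\phi\circ G^j$, so $d_{CC}(H_{j+1}(p),H_j(p))\le C\lambda^{-j}$. Therefore $H_j$ converges uniformly to a continuous map $H$, with $d_{CC}(H(p),H_j(p))\le2C\lambda^{-j}$. This gives, for all $p$, $q$ and $j$,
\begin{equation}\label{eq:shadow}
\big|\lambda^jd_{CC}(H(p),H(q))-d_{CC}(G^j(p),G^j(q))\big|\le4C .
\end{equation}

Suppose $L^{-j-1}<d_R(p,q)\le L^{-j}$ with $j\ge0$. By \eqref{eq:lip}, $d_R(G^j(p),G^j(q))\lesssim1$. By left invariance and compactness, also $d_{CC}(G^j(p),G^j(q))\lesssim1$. Then \eqref{eq:shadow} yields
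\[
d_{CC}(H(p),H(q))\lesssim\lambda^{-j}\lesssim d_R(p,q)^{\alpha'} .
\]
So $H$ is locally $\alpha$-H\"older from Euclidean $\R^3$ to $\HH$.

If $H(p)=H(q)$, then \eqref{eq:expand} and \eqref{eq:shadow} give $2^jd_R(p,q)\le4C$ for all $j$, so $p=q$. By invariance of domain, $H$ is open. It is at bounded distance from $H_0=\mathrm{id}$, hence proper, and so its image is closed. Thus $H$ is a homeomorphism of $\R^3$ onto $\HH$.
\end{proof}

\end{document}
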